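# Existence of Isospinning Skyrmions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Skyrme model a nucleus with isospin is described classically by a soliton rotating in isospace. Beyond the rigid body approximation, such solitons have been constructed only numerically. We prove that they exist as global energy minimizers, without assuming any symmetry or regularity. For every pion mass $\mu>0$ and angular frequency $0\le\omega<\min(1,\mu)$ there are minimizers of charge $B=1$, of charge $B=2$, and of infinitely many higher charges. For every other charge the least pseudoenergy is realized by at most three clusters. The frequency bound is sharp. The results for $B=2$ and for infinitely many charges also hold in the static massless model, where existence was known only for $B=\pm1$.

## 1 Introduction

The Skyrme model [1] represents nuclei by topological solitons of a pion field, whose charge $B$ is the mass number. Spin and isospin are usually added by rotating a static soliton rigidly [2]. This ignores centrifugal deformations, which matter already for $B=1$ [3].

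Battye, Haberichter and Krusch [4, 5] computed fully deformed isospinning Skyrmions with $B=1$–$4,8$. They found changes of symmetry and breakup into clusters, and took the limiting frequency to be $\omega=\mu$. For Hopf solitons, Harland, Jäykkä, Shnir and Speight [6] observed that the pseudoenergy is unbounded below when $\omega>\min(1,\mu)$, and expected this to be generic for Skyrme-type models. A computation in a finite box cannot prove that a minimizer exists on $\mathbb R^3$, where clusters may separate indefinitely.

Rigorous results are scarce even at $\omega=0$. Esteban [7] and Lin and Yang [8] proved that the massless model has minimizers for $B=\pm1$, and reduced higher charges to unproved strict binding inequalities. Esteban's erratum records that even the non-strict inequalities are open, for lack of a way to cut off a finite-energy field. Manton, Schroers and Singer [9] proved attraction between massless solitons, assuming Hölder continuous currents and leading multipoles whose orders differ by at most two. Schroers [10] drew conditional existence results from this. We know of no unconditional existence theorem for a global minimizer on $\mathbb R^3$ with $|B|\ge2$ or $\omega\neq0$.

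Here we prove such a theorem. Section 2 sets up the problem and states the results. Section 3 develops a method for joining fields of merely finite energy, and applies it first to low and then to high charges. Section 4 summarizes what is proved and what remains open.

## 2 The Variational Problem for Isospinning Skyrmions

We use the units of [4, 5]. The field is $\phi=(\sigma,\pi):\mathbb R^3\to S^3$ and the vacuum is $n=(1,0,0,0)$. With $A=(\partial_i\phi\wedge\partial_j\phi)_{i<j}$, the static energy is
$$M=\int\mathcal E,\qquad \mathcal E=|\nabla\phi|^2+|A|^2+\mu^2|\phi-n|^2 .$$
Let $\mathcal C$ be the usual finite-energy class of $H^1_{\rm loc}$ maps with $M<\infty$ and $\phi-n\in L^6$. The baryon density $\mathcal B=\det(\phi,\nabla\phi)/2\pi^2$ satisfies $|\mathcal B|\le C\mathcal E$ and $|\mathcal B|^{4/3}\le C|A|^2$. Esteban and Müller [11] proved that $B=\int\mathcal B$ is an integer for every $\phi\in\mathcal C$.

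Let $U_{ij}$ be the isospin inertia tensor and put $\xi=(0,-\pi_2,\pi_1,0)$, so that
$$U_{33}=2\int\Big(|\xi|^2+\sum_j|\xi\wedge\partial_j\phi|^2\Big).$$
Solutions isospinning about the third axis are the critical points of the pseudoenergy $F=M-\frac12\omega^2U_{33}=\int f$ [4, 6]. Explicitly,
$$f=|\nabla\phi|^2-\omega^2\sum_j|\xi\wedge\partial_j\phi|^2+|A|^2+\sum_a m_a^2\pi_a^2+\mu^2(1-\sigma)^2,\tag{1}$$
where $m_1=m_2=\sqrt{\mu^2-\omega^2}$ and $m_3=\mu$. The energy at fixed isospin $\mathbf K$ is $H=M+\frac12\mathbf K\cdot U^{-1}\mathbf K$.

Let $I(B)$ be the infimum of $F$ over fields of charge $B$ in $\mathcal C$. Let $\mathcal S$ be the set of $B\ne0$ for which it is attained. Reflection shows that $I(-B)=I(B)$ and $\mathcal S=-\mathcal S$.

**Theorem 1.** *Let $\mu>0$ and $0\le\omega<\min(1,\mu)$.*

(a) *$I(B+B')\le I(B)+I(B')$ for all integers $B,B'$.*

(b) *$\mathcal S$ contains $\pm1$ and $\pm2$, and is infinite.*

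(c) *Every $B\neq0$ is a sum of at most three charges $b_i\in\mathcal S$ with $I(B)=\sum I(b_i)$. Two suffice if $\omega=0$. Moreover, $\mathcal S\cap[1,X]$ has at least $cX^{1/3}$ elements for $X\ge1$.*

(d) *If $B\notin\mathcal S$, one of the minimizers in (c) has no charged-pion tail, in the sense of Section 3.5. If also $\omega=0$, that minimizer equals $n$ outside a bounded set.*

*Parts (a) and (b) also hold for $\mu=\omega=0$.*

**Theorem 2.** *Let $\mu>0$ and $B\neq0$.*

(a) *A minimizer of $F$ with $\omega>0$ minimizes $H$ in its charge sector at $\mathbf K=(0,0,\omega U_{33})$. It isospins about a principal axis of largest moment of inertia.*

(b) *If $\omega>\min(1,\mu)$, then $I(B)=-\infty$. Every local minimizer of $H$ has frequency $|U^{-1}\mathbf K|\le\min(1,\mu)$. Here "local" refers to the $L^2$ distance between the triples $(\phi,\nabla\phi,A)$.*

## 3 Analytical Results

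Until Section 3.6 the parameters are those of Theorem 1, so $c\mathcal E\le f\le\mathcal E$. Sections 3.1–3.4 include $\mu=\omega=0$. Positive constants $c,C$ may depend on $\mu$, $\omega$ and the energies of the given fields, but never on the auxiliary parameters $R,\ell,\tau$. For a map on a surface, $\mathcal E$ is formed from tangential derivatives.

### 3.1 Joining Fields Across a Thin Layer

A field of small energy need not be uniformly close to $n$, so it cannot be cut off by linear interpolation. Luckhaus [12] overcame this for the Dirichlet energy by extending boundary values radially into small cubes. Such an extension has infinite Skyrme energy unless the boundary map has rank at most one. We therefore first deform the boundary map to one of rank at most one. The construction adapts the use of distance spheres to bound Urysohn width [13].

**Lemma 1.** *Let $v\in H^1(S^2,\mathbb R^4)$ and $D=\int|\nabla v|^2$. There is $w\in H^1(S^2,\mathbb R^4)$ such that, almost everywhere,*
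$$|w-v|\le7\sqrt D,\qquad \operatorname{rank}dw\le1,\qquad |dw(X)|\le14|dv(X)|\ \text{ for all tangent vectors }X.$$

*Proof.* Assume $D>0$ and put $\kappa=\sqrt D$. Take a smooth $\tilde v$ close to $v$ in $H^1$. Give $S^2$ the metric $|d\tilde v|^2+\epsilon g_{\rm round}$. For a close enough approximation and small $\epsilon$, its area is at most $\kappa^2$. Let $\rho$ be the distance from a fixed point in this metric.

We claim that, for each integer $j\ge0$, every component $O$ of $\{|\rho-j\kappa|<\kappa\}$ has diameter at most $7\kappa$. This is clear for $j\le2$. Otherwise the coarea formula gives $s\in((j-2)\kappa,(j-1)\kappa)$ such that $\{\rho=s\}$ has length at most $\kappa$. Let $\Omega$ be the component of $\{\rho>s\}$ containing $O$. Its complement is a closed ball with the other components attached, and so is connected. Two closed connected sets covering $S^2$ have connected intersection. Hence $\partial\Omega$ is connected, and its diameter is at most $\kappa$. Following a shortest path to the base point, each point of $O$ reaches $\partial\Omega$ within distance $3\kappa$. This proves the claim.

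The functions $\chi_O=(1-|\rho/\kappa-j|)\mathbf 1_O$ form a partition of unity with at most two nonzero terms at each point. Choose $x_O\in O$ and set $\tilde w=\sum\chi_O\tilde v(x_O)$. Then $\tilde w$ is Lipschitz and $|\tilde w-\tilde v|\le7\kappa$. Almost everywhere,
$$d\tilde w=\kappa^{-1}\big(\tilde v(x_{O'})-\tilde v(x_O)\big)\,d\rho$$
for two overlapping components $O,O'$. So $d\tilde w$ has rank at most one, and $|d\tilde w(X)|^2\le14^2(|d\tilde v(X)|^2+\epsilon|X|^2)$.

Let $\tilde v\to v$ and $\epsilon\to0$, and take a weak $H^1$ limit $w$. The derivative bound persists, by lower semicontinuity on each measurable set for a countable dense family of vector fields $X$. The rank condition persists because $d\tilde w^a\wedge d\tilde w^b=d(\tilde w^a d\tilde w^b)$ converges in distributions. ∎

**Lemma 2.** *There is $c_1>0$ with the following property. Let $0<\ell\le1$, and let $v,v'\in H^1_{\rm loc}(\mathbb R^2,S^3)$ satisfy*
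$$P:=\int\big(\mathcal E(v)+\mathcal E(v')+\ell^{-2}|v-v'|^2\big)\le c_1\ell^2 .$$
*Then some $u:\mathbb R^2\times[0,\ell]\to S^3$ has traces $v,v'$ and $\int\mathcal E(u)\le C\ell P$.*

*Proof.* By Fubini's theorem there is a square grid of mesh $\ell$ on which $v,v'$ are continuous and locally $H^1$, and on which the integrand of $P$ has integral at most $CP/\ell$. The one-dimensional Sobolev inequality gives $|v-v'|^2\le CP$ on the grid.

On the vertical faces above the grid, interpolate linearly and normalize to unit length. The vertical derivative is at most $C|v-v'|/\ell\le C$, so the Skyrme term there is bounded by a multiple of the Dirichlet term. We now have $H^1$ data on the boundaries of cubes of side $\ell$, with total energy at most $CP$.

Consider one cube, identified with the ball of radius $\ell$ by a bi-Lipschitz map. Its boundary data $v_0$ have Dirichlet integral $D\le Cc_1\ell^2$. Take $w$ from Lemma 1. Interpolate linearly from $v_0$ at radius $\ell$ to $w$ at radius $\ell/2$, and use $w(x/|x|)$ inside. For small $c_1$ the result has length at least $1/2$, so we may normalize it.

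In the inner ball $A=0$, and the Dirichlet energy is at most $C\ell D$. In the shell, each tangential derivative is dominated by the same derivative of $v_0$, so the tangential minors are at most $C|A(v_0)|$. The radial derivative is at most $C\sqrt D/\ell\le C$, so the mixed minors are at most $C|\nabla v_0|$. Finally, $|u-n|\le C(|v_0-n|+\sqrt D)$. The cube therefore has energy at most $C\ell\int\mathcal E(v_0)$. Sum over the cubes. ∎

### 3.2 The Interaction Energy of Two Fields

Regard $S^3$ as the unit quaternions, with $n=1$. Let $\zeta$ be a Lipschitz field of imaginary quaternions with $z:=|\zeta|+|\nabla\zeta|\le1$. Put
$$y^2=|\nabla\zeta|^2+\mu^2|\zeta|^2,\qquad q(u,u')=\sum_a(\nabla u_a\cdot\nabla u'_a+m_a^2u_au'_a).$$
Then
$$f(e^\zeta\phi)=f(\phi)+2q(\pi,\zeta)-2(r_a\zeta_a+r_{aj}\partial_j\zeta_a)+q(\zeta,\zeta)+\mathcal R,\tag{2}$$
where $r_a,r_{aj}$ depend only on $\phi$, and
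$$|r_a|\le C\mathcal E,\qquad|r_{aj}|\le C(\mathcal E+|\phi-n||\nabla\phi|),\tag{3}$$
$$|\mathcal R|\le C\big(z^2\mathcal E+zy\,\mathcal E^{1/2}+y^2z+y^2|\phi-n|\big).\tag{4}$$

To verify this, apply Taylor's formula in $s\in[0,1]$ to $f(e^{s\zeta}\phi)$. Left multiplication is an isometry, so the derivative terms of (1) can be computed from $X_j=e^{-s\zeta}\partial_j(e^{s\zeta}\phi)$ and $\eta=e^{-s\zeta}\xi(e^{s\zeta}\phi)$. With primes denoting $s$-derivatives,
$$X_j'(0)=(\partial_j\zeta)\phi,\qquad|X_j'|=|\partial_j\zeta|,\qquad|X_j''|\le C|\zeta||\nabla\zeta|,$$
$$|\eta|\le|\phi-n|+|\zeta|,\qquad|\eta'|\le C|\zeta|,\qquad|\eta''|\le C|\zeta|^2 .$$
These bounds give (2)–(4) for the first two terms of (1). The Skyrme term has first derivative $O(|A||\nabla\phi||\nabla\zeta|)$ at $s=0$, and second derivative $O(z^2\mathcal E+|A||\nabla\zeta|^2+|\nabla\zeta|^4)$. The potential is a smooth function with quadratic part $\sum m_a^2\pi_a^2$ at $n$, and it vanishes if $\mu=0$.

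The charge is constant along $e^{s\zeta}\phi$, since it is continuous and integer-valued. A minimizer therefore satisfies
$$\int\big(q(\pi,\zeta)-r_a\zeta_a-r_{aj}\partial_j\zeta_a\big)=0\tag{5}$$
for all such $\zeta$ with $\zeta\in L^6$ and $y\in L^2$.

Now let $\phi^1,\phi^2\in\mathcal C$ have charges $B_1,B_2$. We will join $\phi^1$ to the mirror image of $\phi^2$ across a plane $x_3=R$. Define
$$T(R)=\sum_i\int_{x_3>R}f(\phi^i),\qquad Q(R)=-T'(R).$$
If $T(R)=0$ for some $R$, the fields join directly. The result has charge $B_1-B_2$ and pseudoenergy exactly $F(\phi^1)+F(\phi^2)$.

Suppose instead that $T>0$ everywhere, and write $t=T(R)^{1/8}$. For almost every $R$, the traces on the plane are in $H^1_{\rm loc}$ with energy at most $CQ(R)$. Call such an $R$ *good* if
$$T(R-d)\le(t+d)^8\quad\text{for all }d\ge0.\tag{6}$$
This implies $Q(R)\le8t^7$.

There are arbitrarily large good $R$. Indeed, (6) holds wherever $R+T(R)^{1/8}$ reaches a value for the first time. This function is locally absolutely continuous and tends to $\pm\infty$ with $R$. It maps null sets to null sets, so the first-passage points beyond any given level cannot form a null set.

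For good $R$ put $\ell=t^2$. As in [9], we use the Fourier transform in the plane, normalized to be unitary. Let $g^i=\pi^i(\cdot,R)$ and $\lambda_a=(|k|^2+m_a^2)^{1/2}$. Define fields $h^i$ on $\mathbb R^3$ by
$$\hat h^i_a(k,x_3)=\mathbf 1_{|k|\le1/\ell}\;e^{-\lambda_a|x_3-R|}\,\hat g^i_a(k).$$
Integration by parts gives
$$N_{ij}:=\sum_a\int_{|k|\le1/\ell}\lambda_a\,\hat g^i_a\,\overline{\hat g^j_a}\,d^2k=\int_{x_3>R}q(h^i,h^j)=\int_{x_3>R}q(\pi^i,h^j).\tag{7}$$
In particular, $N:=N_{11}+N_{22}\le CT$.

**Proposition 3.** *Along any sequence of good $R\to\infty$ there are, for large $R$, fields $\Phi_R\in\mathcal C$ of charge $B_1-B_2$ with $F(\Phi_R)\to F(\phi^1)+F(\phi^2)$. If both $\phi^i$ are minimizers and $N_{12}\ge\theta N$ for a fixed $\theta>0$, then $F(\Phi_R)<F(\phi^1)+F(\phi^2)$ for large $R$.*

*Proof.* **Step 1: bounds on $h^i$.** Put $d=|x_3-R|$. The Cauchy–Schwarz inequality in $k$ gives
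$$|h^i|^2+|\nabla h^i|^2\le CT\,W(d),\qquad W(d)=(\ell+d)^{-1}+(\ell+d)^{-3}.\tag{8}$$
Hence $|h^i|+|\nabla h^i|\le Ct$. We claim that
$$\int W(d)\big(\mathcal E(\phi^i)+|\phi^i-n|^6\big)\to0.\tag{9}$$
By (6) and the Sobolev inequality on a half-space, the bracket has integral at most $C(t+s)^8$ over $\{d\le s\}$. The region $d\le t$ thus contributes at most $Ct^8\ell^{-3}=Ct^2$. By dyadic summation, $t\le d\le\delta$ contributes at most $C\delta^5$ for $\delta<1$. The contribution of $d\ge\delta$ tends to zero by dominated convergence. This proves (9).

Take $\phi=\phi^i$ and $\zeta=h^j$ in (4). We have $\int y^2\le CT$ and $|\phi-n|\le\delta+\delta^{-5}|\phi-n|^6$. Together with (8) and (9), these give
$$\int|\mathcal R|=o(T).\tag{10}$$
Also $\|\nabla h^j\|_3\to0$, by interpolation between $L^2$ and $L^\infty$. The Hölder and Sobolev inequalities then give
$$\int_{x_3>R}|\phi^i-n||\nabla\phi^i||\nabla h^j|\le CT\|\nabla h^j\|_3=o(T).\tag{11}$$

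**Step 2: construction.** On $x_3<R$ consider $e^{h^2}\phi^1$ and $e^{h^1}\phi^2$. Their traces $v^1,v^2$ have energy at most $CQ$, and
$$v^1-v^2=(g^1-h^1)-(g^2-h^2)+O\Big(\sum_i\big(|h^i|^2+|\phi^i-n|^2\big)\Big).$$
On the plane, $\|g^i-h^i\|_2^2\le C\ell^2Q$. The last term has squared $L^2$ norm at most $CT^2$, because the half-space Dirichlet norm controls the $L^4$ norm of the trace. Hence Lemma 2 applies with
$$P\le C(Q+\ell^{-2}T^2)\le Ct^7\ll\ell^2 .$$
It gives a layer of energy at most $Ct^9=o(T)$.

Let $\Phi_R$ consist of $e^{h^2}\phi^1$, this layer, and the mirror image of $e^{h^1}\phi^2$. The linear terms in (2) have integral $o(1)$, so $F(\Phi_R)$ has the stated limit. Moreover,
$$|\mathcal B(e^\zeta\phi)-\mathcal B(\phi)|\le C|\nabla\zeta|\big(|A|+|\nabla\zeta||\nabla\phi|+|\nabla\zeta|^2\big).$$
So the charge of $\Phi_R$ is $B_1-B_2+o(1)$. Being an integer, it equals $B_1-B_2$ for large $R$.

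**Step 3: the energy gain.** For minimizers, (5) says that the linear terms integrated over $x_3<R$ equal minus their integral over $x_3>R$. By (3), (7), (8) and (11), this is $-2N_{12}+o(T)$ for each field. The quadratic terms contribute $N$, and discarding the tails saves $T$. With (10) we obtain
$$F(\Phi_R)=F(\phi^1)+F(\phi^2)-T+N-4N_{12}+o(T).\tag{12}$$

Next, $f\ge(1-\omega^2|\xi|^2)|\nabla\pi|^2+\sum m_a^2\pi_a^2$. By (11), multiplying $\nabla\pi^i$ by $(1-\omega^2|\xi|^2)^{1/2}$ changes the last integral in (7) by $o(T)$. Cauchy–Schwarz now gives $N\le\sqrt{TN}+o(T)$, and so $N\le T+o(T)$.

We may take $\theta\le1/4$. The correction in (12) is then at most $-4\theta T+o(T)$, which is negative. ∎

Applying the first assertion, or the direct joining, to near-minimizers of charges $B$ and $-B'$ proves Theorem 1(a).

### 3.3 Breakup of Minimizing Sequences

For $\phi\in\mathcal C$ and continuous $G:S^3\to\mathbb R$ with mean $\langle G\rangle$,
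$$\int G(\phi)\,\mathcal B=\langle G\rangle B.\tag{13}$$
To see this, compose $\phi$ with the flow of a smooth vector field $X$ vanishing at $n$. The charge stays constant, so $\int(\operatorname{div}X)(\phi)\,\mathcal B=0$. Every smooth function of mean zero is such a divergence: solve Poisson's equation and subtract a Killing field. Uniform approximation gives (13).

The next lemma adapts the concentration-compactness argument of [7, 8].

**Lemma 4.** *Every $B\ne0$ has a splitting, that is, a finite list $b_i\in\mathcal S$ with $B=\sum b_i$ and $I(B)=\sum I(b_i)$. In any splitting, $I(b_i+b_j)=I(b_i)+I(b_j)$ for $i\ne j$.*

*Proof.* Take a minimizing sequence. For each member, rank the unit lattice cubes in decreasing order of the volume that $\{|\phi-n|>1/2\}$ occupies in them. By the $L^6$ bound, this volume is at most $C/j$ beyond rank $j$.

In those cubes, for large $j$, apply the Sobolev–Poincaré inequality to $(|\phi-n|-1/2)_+$. It shows that the volume $V$ of $\{|\phi-n|>1\}$ in the cube satisfies $V^{1/3}\le C\int_{\rm cube}|\nabla\phi|^2$. These volumes therefore sum to at most $Cj^{-2/3}$. Choose $G$ of mean one supported in $\{|\phi-n|>1\}$. By the $L^{4/3}$ bound on $\mathcal B$, the cubes beyond rank $j$ contribute at most $Cj^{-1/6}$ to $\int|G(\phi)\mathcal B|$. Fix $j$ so that this is below $1/2$.

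Along a subsequence, the first $j$ cubes form groups of bounded diameter whose mutual distances diverge. Translate each group to the origin and take weak $H^1_{\rm loc}$ limits $\phi^i\in\mathcal C$, with charges $b_i$. By weak continuity of minors [14], $A$ converges weakly in $L^2_{\rm loc}$ and $\mathcal B$ in $L^{4/3}_{\rm loc}$. Using (13) and large balls around the groups, we get $|B-\sum b_i|\le1/2$. Hence $B=\sum b_i$.

The density $f$ is nonnegative, continuous in $\phi$, and convex in $(\nabla\phi,A)$. Lower semicontinuity and Theorem 1(a) give
$$I(B)\ge\sum F(\phi^i)\ge\sum I(b_i)\ge I(B).$$
So each $\phi^i$ is a minimizer, and we discard those of charge zero. Finally, a strict inequality $I(b_i+b_j)<I(b_i)+I(b_j)$ would give $I(B)<\sum I(b_i)$ by Theorem 1(a). ∎

### 3.4 Charges One and Two

**Lemma 5.** *If $b\in\mathcal S$, then $I(2b)<2I(b)$ or $2b\in\mathcal S$.*

*Proof.* Let $\phi^1$ be a minimizer of charge $b$. Obtain $\phi^2$ by reversing one pion component, which gives a minimizer of charge $-b$. The function $T$ does not depend on the component chosen. (Choosing signs of pion components to produce attraction is an idea of Castillejo and Kugler; see [9, 10].)

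If $T$ vanishes somewhere, direct joining gives a field of charge $2b$ and pseudoenergy $2I(b)$. Either this field is a minimizer or $I(2b)<2I(b)$.

Otherwise, for each good $R$, reverse the component that contributes least to $N_{11}$. Along a subsequence this is always the same component. Then $N_{12}\ge N_{11}/3=N/6$, and Proposition 3 gives $I(2b)<2I(b)$. ∎

Call a splitting *shortest* if it has the fewest possible terms. Its charges are distinct, since Lemmas 4 and 5 would let us merge two equal ones. Thus every nonzero integer is a sum of distinct elements of $\mathcal S$, and **$\mathcal S$ is infinite**.

**Lemma 6.** *There is $\gamma>0$ with $I(b)\ge\gamma|b|$ for all $b$, and $I(1)<3\gamma$.*

*Proof.* We use Faddeev's argument and its variant for potentials [15]. Let $J=2\pi^2|\mathcal B|$. The first two terms of (1) together are at least $3(1-|\xi|^2)^{2/3}J^{2/3}$, and $|A|^2\ge3J^{4/3}$. The inequality of arithmetic and geometric means gives
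$$f\ge6(1-|\xi|^2)^{1/3}J,\qquad f\ge4\sqrt\mu\,(1-\sigma)^{1/2}J .$$
The coefficients of $J$ have means $9/2$ and $128\sqrt{2\mu}/(15\pi)\ge3.84\sqrt\mu$ on $S^3$. By (13) we may take $\gamma=2\pi^2\cdot3.84\max(1,\sqrt\mu)$.

For the upper bound use the hedgehog with profile $\pi(1-r/L)_+$. Since $\int_0^\infty x^{-2}\sin^4x\,dx=\pi/4$,
$$F\le M\le4\pi\Big[\Big(\frac{\pi^2}3+1\Big)L+\frac{5\pi^2}{4L}+\Big(\frac23-\frac4{\pi^2}\Big)\mu^2L^3\Big]\le2\pi^2\Big[2.74L+\frac{7.86}L+0.17\mu^2L^3\Big].$$
Taking $1/L=\max(1,\sqrt\mu)$ gives $I(1)\le2\pi^2\cdot10.77\max(1,\sqrt\mu)<3\gamma$. ∎

**$B=1$.** A splitting with several terms has $\sum|b_i|\ge3$. This would give $I(1)\ge3\gamma$, so $1\in\mathcal S$.

**$B=2$.** Suppose $2\notin\mathcal S$. A shortest splitting of $2$ has at least two terms, all distinct and none equal to $\pm2$. Some term has $|b_i|\ge3$, so it costs at least $3\gamma>I(1)$. Any other term has $|b_j|=1$ or $|b_j|\ge3$, so it costs at least $I(1)$. Then $I(2)>2I(1)$, contradicting Theorem 1(a).

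This proves Theorem 1(b).

### 3.5 Higher Charges

Now let $\mu>0$. To bind two different minimizers we need their asymptotic fields. Let $\phi$ be a minimizer of nonzero charge, and define $T,Q,g$ from $\phi$ alone. The estimates below hold for any choice of the $x_3$ direction.

#### 3.5.1 Decay of the energy

There are $c_2>0$ and $C_0\ge1$ such that, for $0<\ell\le1$ and almost every $R$ with $T(R)\le c_2\ell^5$,
$$T\le C_0\ell Q+C\ell^{-3}\sup_k|\hat g(k)|^2.\tag{14}$$
This is immediate if $Q\ge c_2\ell^4$. Otherwise Lemma 2 joins $v=\phi(\cdot,R)$ to the constant $n$. For small $c_2$, replacing the tail by this layer preserves the charge. Minimality then gives
$$T\le C\ell Q+C\ell^{-1}\|v-n\|_2^2.\tag{15}$$
Now $|v-n|^2=|g|^2+\frac14|v-n|^4$. The embedding $H^1(\mathbb R^2)\subset L^4$ gives $\|v-n\|_4^4\le CQ^2\le C\ell^2Q$. Splitting frequencies at $1/\ell$ gives $\|g\|_2^2\le C\ell^2Q+C\ell^{-2}\sup|\hat g|^2$. This proves (14).

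With $\ell=1$, the same two cases and (15) give $T\le-CT'$ for large $R$. So $T$ decays exponentially in every direction, and
$$\beta:=\sup\Big\{\tau:\int e^{\tau|x|}f<\infty\Big\}>0 .$$

#### 3.5.2 Pion tails

Equation (5) reads $(-\Delta+m_a^2)\pi_a=r_a-\partial_jr_{aj}$. Since $\mu>0$, (3) gives $|r_a|+|r_{aj}|\le Cf$. Hence
$$Y_a(p)=\int(r_a+p_jr_{aj})\,e^{p\cdot x}\,d^3x$$
is holomorphic for $p\in\mathbb C^3$ with $|\operatorname{Re}p|<\beta$.

We say that $\pi_a$ *has a tail* if $m_a<\beta$ and its Yukawa amplitude $Y_a(m_a\nu)$ is nonzero for some $\nu\in S^2$. The charged pions are $\pi_1,\pi_2$. Let $m_*\in\{m_1,\mu,\infty\}$ be the least mass of a component with a tail, with $m_*=\infty$ if there is none.

For $0<\tau<\beta$ put $Z(\tau)=\int e^{\tau x_3}f$. Then
$$\Big|\hat g_a(k)-\mathbf 1_{\lambda_a<\tau}\frac{Y_a(-ik,\lambda_a)}{4\pi\lambda_a}e^{-\lambda_aR}\Big|\le Ce^{-\tau R}Z(\tau).\tag{16}$$
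Indeed, solving the field equation gives
$$\hat g_a=\int(r_a\Gamma+r_{aj}\partial_j\Gamma),\qquad\Gamma=\frac{e^{-i(k_1x_1+k_2x_2)-\lambda_a|x_3-R|}}{4\pi\lambda_a}.$$
If $\lambda_a\ge\tau$, then $|\Gamma|+|\nabla\Gamma|\le Ce^{\tau(x_3-R)}$. If $\lambda_a<\tau$, the same bound holds after subtracting the exponential that equals $\Gamma$ on $x_3<R$. That exponential produces the main term in (16).

**Lemma 7.** *We have $\beta\ge2m_*$. If $m_*=\infty$, then $\phi=n$ outside a bounded set.*

*Proof.* Let $0<\tau<\min(\beta,m_*)$. If $m_a<\tau$, then $Y_a(m_a\nu)=0$ for all $\nu$. For a horizontal unit vector $\hat k$, the function $s\mapsto Y_a(m_a\hat k\sin s,m_a\cos s)$ therefore vanishes for real $s$. It is holomorphic on the strip $m_a\cosh(\operatorname{Im}s)<\beta$, so it vanishes there too. Taking $s$ imaginary shows that the main term in (16) is zero.

Set $\ell=(1+4C_0\tau)^{-1}$, and define $R_0$ by $e^{-\tau R_0}Z(\tau)=c_2\ell^5$. For $R\ge R_0$ we have $T\le e^{-\tau R}Z(\tau)\le c_2\ell^5$. So (14) and (16) give
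$$T'+4\tau T\le C\tau e^{-2\tau(R-R_0)},\qquad\text{whence}\qquad T(R)\le Ce^{-2\tau(R-R_0)}.\tag{17}$$
Decay at rate $2\tau$ in every direction implies $\beta\ge2\tau$. Thus $\beta\ge2\min(\beta,m_*)$, which forces $\beta\ge2m_*$.

If $m_*=\infty$, then (17) holds for every $\tau>0$. Splitting the integral at $x_3=R_0$ gives
$$Z(3\tau/2)\le Ce^{3\tau R_0/2}\le\big[C(1+\tau)^5Z(\tau)\big]^{3/2}.$$
So replacing $\tau$ by $3\tau/2$ increases $\tau^{-1}\log Z(\tau)$ by at most $\tau^{-1}\log(C(1+\tau)^5)$. These increments are summable along $\tau=(3/2)^j$. Hence $Z(\tau)^{1/\tau}$ is bounded along this sequence, and $f$ vanishes for large $x_3$. The same holds in every direction. ∎

#### 3.5.3 Binding of different clusters

**Lemma 8.** *If minimizers of charges $b,b'$ have the same finite value $m_*=m$, then $I(b+b')<I(b)+I(b')$.*

*Proof.* Call the minimizers $\phi^1,\phi^2$. Let $\alpha^i$ be the real vector of amplitudes $Y^i_a(0,0,m)$, over those $a$ with $m_a=m$.

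Rotate each field in space so that $\alpha^i\ne0$. Orthogonal transformations among the pions of mass $m$ preserve $F$, so we may arrange $\alpha^1\cdot\alpha^2>0$. The reflection $x_1\mapsto-x_1$ preserves $\alpha^i$ and reverses the charge. We may therefore also arrange that the charges are $b$ and $-b'$.

Return to the notation of Proposition 3. Use (16) with $\tau=1.9m$, which Lemma 7 allows. Components lighter than $m$ have zero main term, and heavier ones are exponentially smaller. By Laplace's method, the main terms contribute to (7) the amount
$$\big(\alpha^i\cdot\alpha^j+o(1)\big)\frac{e^{-2mR}}{16\pi R}.\tag{18}$$
On $|k|\le1$ the error in (16) is negligible, so $T\ge cN\ge ce^{-2mR}/R$. On all of $|k|\le1/\ell$, the squared norm of the error in the inner product (7) is therefore at most
$$C\ell^{-3}e^{-3.8mR}=CT^{-3/4}e^{-3.8mR}\le CR^{3/4}e^{-2.3mR}.$$
Hence $N_{ij}$ itself has the form (18). It follows that $N_{12}/N$ has a positive limit, and Proposition 3 applies. ∎

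Take a shortest splitting of $B$, with a minimizer for each term. By Lemmas 4 and 8, no two of them have the same finite $m_*$. No two have $m_*=\infty$ either. By Lemma 7 they could be placed side by side, giving a minimizer of charge $b_i+b_j$ and a shorter splitting.

There are three possible values of $m_*$, and only two if $\omega=0$. This bounds the number of terms as claimed. If there are several terms, one has $m_*>m_1$, which with Lemma 7 proves part (d).

Finally, $\gamma|b_i|\le I(B)\le|B|I(1)$ gives $|b_i|<3|B|$. Every integer in $[1,X/3]$ is thus a sum of at most three elements of $\mathcal S\cap[-X,X]$. This gives the count in part (c) and completes the proof of Theorem 1.

### 3.6 Fixed Isospin and the Critical Frequency

We now prove Theorem 2. Put $\boldsymbol\omega=(0,0,\omega)$.

Isorotating a minimizer of $F$ preserves $M$, so it cannot increase $U_{33}$. Thus $U_{33}$ is the largest eigenvalue of $U$, and $U\boldsymbol\omega=\mathbf K$. For every field of charge $B$, completing the square gives $H\ge F+\boldsymbol\omega\cdot\mathbf K$, with equality when $U\boldsymbol\omega=\mathbf K$. This proves part (a).

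For part (b), consider $\chi=(\cos u,\sin u,0,0)$ with $u\in C_c^\infty$. This field has charge zero, and
$$f(\chi)=(1-\omega^2\sin^2u)|\nabla u|^2+2\mu^2(1-\cos u)-\omega^2\sin^2u .$$

- If $\omega>\mu$, take $u=\epsilon u_0$ with $\int|\nabla u_0|^2<(\omega^2-\mu^2)\int u_0^2$.
- If $\omega>1$, take $u_0=\pi/2$ on the unit ball. Add to $u_0(x/\epsilon)$ an oscillation supported in $|x|<\epsilon$, with amplitude at most $\epsilon$ and Dirichlet integral $\sqrt\epsilon$. Then $M(\chi)\sim\sqrt\epsilon$ and $F(\chi)\sim(1-\omega^2)\sqrt\epsilon$.

In both cases $M(\chi)\to0$ and $F(\chi)\le-cM(\chi)$ as $\epsilon\to0$.

Multiply any $\phi\in\mathcal C$ by a translate of $\chi$. The charge is unchanged. As the translate goes to infinity, the energy of $\phi$ on its support tends to zero. So $M$ and $U$ change by $M(\chi)+o(1)$ and $U(\chi)+o(1)$. Repeating this shows that $I(B)=-\infty$.

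Now suppose $\phi$ has frequency $\omega>\min(1,\mu)$ at isospin $\mathbf K$. Choose axes so that $U^{-1}\mathbf K=\boldsymbol\omega$. Since $|U(\chi)|\le CM(\chi)$, a sufficiently distant copy of $\chi$ changes $H$ by $F(\chi)+O(M(\chi)^2)$. This is negative for small $\epsilon$, and the perturbation is arbitrarily small. So $\phi$ is not a local minimizer. ∎

## 4 Conclusions

We have established the following properties of isospinning Skyrmions, with all deformations allowed.

(i) *Existence:* Global minimizers with $B=1$, $B=2$ and infinitely many higher charges exist at every frequency below $\min(1,\mu)$. The same holds for static massless Skyrmions.

(ii) *Limits on breakup:* The charge-2 minimum is always attained at finite separation. For any charge, at most three clusters are needed, and clusters whose lightest tails have the same mass always bind.

(iii) *Critical frequency:* Energy minimizers cannot isospin faster than $\min(1,\mu)$. For $\mu>1$ this is below the limit $\omega=\mu$ used in [4, 5]. Solutions in between may be critical points, but they are not local minimizers of the continuum energy.

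(iv) *Choice of axis:* A pseudoenergy minimizer isospins about an axis of largest moment of inertia. This agrees with the preferred axes found numerically for $B=2$ and $B=4$ in [4, 5].

We have not proved existence for every $B$. The remaining obstruction is a minimizer whose charged-pion amplitude vanishes in all directions. For $\omega=0$ and $\mu>0$ such a field is constant outside a ball, so analyticity of minimizers would give existence for all charges. The regularity and symmetry of the minimizers, and the endpoint $\omega=\min(1,\mu)$, also remain open.

## References

[1] T. H. R. Skyrme, Proc. R. Soc. Lond. A 260 (1961) 127.

[2] G. S. Adkins, C. R. Nappi and E. Witten, Nucl. Phys. B 228 (1983) 552.

[3] R. A. Battye, S. Krusch and P. M. Sutcliffe, Phys. Lett. B 626 (2005) 120.

[4] R. A. Battye, M. Haberichter and S. Krusch, *Classically isospinning Skyrmion solutions*, arXiv:1407.3264.

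[5] M. Haberichter, *Isospinning Skyrmions*, arXiv:1411.4142.

[6] D. Harland, J. Jäykkä, Ya. Shnir and M. Speight, *Isospinning hopfions*, arXiv:1301.2923.

[7] M. J. Esteban, Commun. Math. Phys. 105 (1986) 571; erratum, 251 (2004) 209, complete version arXiv:math-ph/0401042.

[8] F. Lin and Y. Yang, Commun. Math. Phys. 249 (2004) 273.

[9] N. S. Manton, B. J. Schroers and M. A. Singer, *The interaction energy of well-separated Skyrme solitons*, arXiv:hep-th/0212075.

[10] B. J. Schroers, *On the existence of minima in the Skyrme model*, arXiv:hep-th/0212076.

[11] M. J. Esteban and S. Müller, Proc. R. Soc. Lond. A 436 (1992) 197.

[12] S. Luckhaus, Indiana Univ. Math. J. 37 (1988) 349.

[13] M. Gromov, J. Differential Geom. 18 (1983) 1, Appendix 1; L. Guth, *Volumes of balls in Riemannian manifolds and Uryson width*, arXiv:1504.07886.

[14] J. M. Ball, Arch. Ration. Mech. Anal. 63 (1977) 337.

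[15] D. Harland, Phys. Lett. B 728 (2014) 518; C. Adam and A. Wereszczyński, *Topological energy bounds in generalized Skyrme models*, arXiv:1311.2939.
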